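\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\def\calA{\mathcal A}\def\calB{\mathcal B}\def\calC{\mathcal C}\def\calE{\mathcal E}
\def\calG{\mathcal G}\def\calI{\mathcal I}\def\calL{\mathcal L}\def\calO{\mathcal O}
\def\calW{\mathcal W}
\def\CC{\mathbb C}\def\FF{\mathbb F}\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\def\TT{\mathbb T}\def\ZZ{\mathbb Z}
\def\gp{\mathfrak p}\def\gn{\mathfrak n}\def\gm{\mathfrak m}\def\e{\varepsilon}
\def\Fil{\mathrm{Fil}}\def\st{\mathrm{st}}\def\cl{\mathrm{cl}}\def\Iw{\mathrm{Iw}}

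\begin{document}
\title{Slope Distributions of $\calL$-Invariants for Hilbert Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field and $\gp$ an unramified prime of $F$ of degree $f$ above $p\ge5$. A Hilbert eigenform that is Steinberg at $\gp$ has $f$ different $\calL$-invariants. For any absolutely irreducible residual representation $\bar r$, with no condition at $\gp$, (1) we determine the joint limit distribution of their slopes as the weight tends to infinity in an arbitrary positive direction; (2) we show that for almost all forms they are $p$-adically very close to a geometric progression of ratio $p$; and (3) taking $F=\QQ$, we obtain the Bergdall--Pollack distribution conjecture for $\bar r$. For $f\ge2$ the limit need not be uniform: in parallel weight at a prime of degree two, its density consists of two triangles.
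\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $p\ge5$ be a prime. This paper determines how the $\calL$-invariants of Hilbert modular forms at an unramified prime above $p$ are distributed in large weight (Theorem~\ref{main}). The \emph{slope} of a $p$-adic number is its valuation $v_p$, where $v_p(p)=1$.

\subsection{Equidistribution conjectures}
Fix $N$ prime to $p$. Gouv\^ea \cite{Go} predicted that the numbers $\frac{p+1}{k}v_p(a_p)$, for eigenforms in $S_k(\Gamma_0(N))$, equidistribute in $[0,1]$. Bergdall and Pollack found the analogue for $p$-newforms.

\begin{conjecture}[\cite{BP}]\label{BPconj}
For the $p$-new eigenforms in $S_k(\Gamma_0(Np))$ with a given residual representation, the numbers $\frac{2(p+1)}{(p-1)k}v_p(\calL^{-1})$ equidistribute in $[0,1]$ as $k\to\infty$.
\end{conjecture}

Suppose that $p\ge11$ and that the residual representation is irreducible, but reducible and very generic at $p$. Then Gouv\^ea's conjecture follows from the ghost theorem of Liu--Truong--Xiao--Zhao \cite{LTXZ}. An \cite{An} deduced Conjecture~\ref{BPconj} from the same theorem, and his paper is our starting point. Wang \cite{Wang} has since extended the ghost theorem to non-generic reducible cases. See \cite{CG} for related conjectures on congruences, and \cite{BBL} for the number of modular points on a component of a local deformation space.

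Behind these conjectures is a general question: where, among all filtered $(\varphi,N)$-modules, do the automorphic ones lie? The conjectures concern $\QQ_p$, where there is a single parameter. Over a larger local field there is one $\calL$-invariant for each embedding (see \cite{Di,Sp}). Hilbert $U_p$-slopes have been computed in \cite{Bi}, but we know of no published theorem or conjecture on the distribution of these $\calL$-invariants.

\subsection{Assumptions and main results}
Let $F$ be a totally real field of degree $g$, let $\gp\mid p$ be an unramified prime of degree $f$, and let $\gn$ be an ideal prime to $\gp$. Put $K=F_\gp$ and $q=p^f$. Label the embeddings of $K$ into $\bar\QQ_p$ as $\sigma_i=\sigma_0\circ\mathrm{Frob}^i$ for $i\in\ZZ/f$, where $\mathrm{Frob}$ is the arithmetic Frobenius.

We consider Hilbert eigenforms $\pi$ of even weights $\mathbf k=(k_\sigma)$, level $\Gamma_0(\gn\gp)$ and trivial central character. The Galois representation $r_\pi$ is normalized to have inverse cyclotomic determinant. Fix an absolutely irreducible $\bar r:G_F\to\mathrm{GL}_2(\bar\FF_p)$. We count the members of a basis of eigenforms of $S_{\mathbf k}(\gn\gp)_{\bar r}$. The weight runs through a sequence, indexed by a real parameter $T\to\infty$, such that
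\begin{equation}\label{direction}
k_{\sigma_i}/T\to a_i>0\ \ (i\in\ZZ/f),\qquad k_\sigma=O(T)\ \text{ for all }\sigma,\qquad S_{\mathbf k}(\gn\gp)_{\bar r}\ne0.
\end{equation}
``Almost all'' means a proportion tending to $1$.

Write $D_\st(r_\pi|_{G_K})=\bigoplus_iD_{\st,i}$ according to the embeddings, and let $\Fil_i\subset D_{\st,i}$ be the Hodge line. If $\pi$ is $\gp$-new, choose a $\varphi^f$-eigenvector $y\in D_{\st,i}$ with $Ny\ne0$. Define $\calL_i=\calL_i(\pi)$ by $\Fil_i=\langle y+\calL_iNy\rangle$, with $\calL_i=\infty$ if $\Fil_i=\ker N$.

The limit law is described by a random marked circle.

\begin{definition}\label{law}
Let $\Theta$ be the automorphism of $\RR^{\ZZ/f}$ given by
\[(\Theta\xi)_i=\frac{p\xi_i-\xi_{i-1}}{p-1}.\]
Choose $\xi$ at random so that $\Theta\xi$ is uniform in $\prod_i[-a_i,a_i]$, and put $\ell_i=|\xi_i|$. Form a circle with vertices $i\in\ZZ/f$, in which the $i$-th edge joins $i$ to $i+1$ and has length $\ell_i$. Mark the vertices in
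\[J=\{i:\ p\ell_i+\ell_{i-1}<(p-1)a_i\}.\]
If $J\neq\emptyset$, let $\Delta_i$ be the largest distance to $J$ of a point on the $i$-th edge, and put $\Delta=\max_i\Delta_i$. Thus $2\Delta$ is the longest gap between consecutive marked vertices.
\end{definition}

\begin{theorem}[Equidistribution property]\label{main}
For almost all $\gp$-new eigenforms in $S_{\mathbf k}(\gn\gp)_{\bar r}$, every $\calL_i$ is finite and nonzero. The distribution of the vector
\[-\frac1T\Big(\big(v_p(\calL_i)\big)_i,\ \big(v_p(\calL_{i+1}-p\calL_i)\big)_i\Big)\]
converges weakly to that of $\big((\Delta,\dots,\Delta),(\Delta_i)_i\big)$ conditioned on $J\ne\emptyset$.
\end{theorem}

For $f=1$, the conditioned length $\ell_0$ is uniform in $[0,\frac{p-1}{p+1}a_0]$ and $\Delta=\ell_0/2$. Our normalization changes a given residual representation by one of finitely many twists. So we obtain the following.

\begin{corollary}
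Conjecture~\ref{BPconj} holds for all $p\ge5$ and all absolutely irreducible residual representations, including those that are irreducible at $p$.
\end{corollary}

For $f\ge2$ there are two phenomena with no counterpart over $\QQ$.

\begin{corollary}[Geometric progressions]\label{rigid}
Fix a positive function $E(T)=o(T)$. For almost all $\gp$-new eigenforms there is an index $i_*$ such that
\[\calL_{i+1}/(p\calL_i)\equiv1\pmod{p^{E(T)}}\qquad\text{for all }i\ne i_*.\]
In particular the $f$ slopes $v_p(\calL_i)$ form an arithmetic progression with difference exactly $1$. Moreover $\sum_i\calL_i\neq0$, and its slope is the smallest of them.
\end{corollary}

Write $\mathrm{Tri}(x,y,z)$ for the probability measure on $[x,z]$ whose density is a triangle with apex above $y$.

\begin{corollary}[Primes of degree two]\label{quad}
Suppose that $f=2$ and that the weight $k$ is parallel. The distribution of $\frac{2}{(p-1)k}v_p(\calL_i^{-1})$ converges to
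\[\frac{p^2+1}{p(p+1)}\,\mathrm{Tri}\Big(0,\frac1{p+1},\frac1p\Big)+\frac{p-1}{p(p+1)}\,\mathrm{Tri}\Big(\frac1p,\frac2{p+1},\frac{2p}{p^2+1}\Big).\]
\end{corollary}

\begin{remark}
We do not treat ramified $\gp$ or reducible $\bar r$, and we do not separate the two Atkin--Lehner signs as in the refined conjecture of \cite{BP}. Our method determines individual slopes only up to $o(T)$, so it does not recover the integrality theorem of \cite{An}.
\end{remark}

\subsection{Main input: $p$-adic differential equations}
We do not use ghost series. The $(\varphi,\Gamma)$-module of an eigenform carries a connection, whose singularities are the points $\zeta_{p^i}-1$. They lie on concentric circles. Modulo Frobenius there are $f$ annuli between these circles, and they are the edges in Definition~\ref{law}. On each annulus, the growth rate of a horizontal section defines a number $\ell_i$, which we call an \emph{exponent}. It is modeled on the $p$-adic exponents of Christol--Mebkhout \cite{CM}, but what matters here is its archimedean size. Our analytic input is the effective bound of Dwork--Robba \cite{DR}.

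\subsection{Overview of the proof}
There are three steps.
\begin{enumerate}
\item In \S\ref{sec3} we construct analytic functions on the eigenvariety whose size detects whether an exponent lies in a given interval.
\item In \S\ref{sec4} we insert these functions into the Fredholm determinant of $U_\gp$. As in \cite{An}, we study Gauss norms on weight discs of varying radius. Their convexity shows that the distribution of exponents is conserved as the weight moves. The theta operators and the dimension formula then force it to be the law of $(\ell_i)$ in Definition~\ref{law}.
\item In \S\ref{sec5}, which is purely local, we compute the slopes of the $\calL$-invariants from the exponents.
\end{enumerate}

\subsection{A byproduct: the $\gp$-old forms}
The event $J=\emptyset$ describes the $\gp$-old forms. Let $\alpha,\alpha'$ be the two $U_\gp$-eigenvalues of such a form, normalized as in \S\ref{forms}. Write the lines $\Fil_i$ and $\varphi(\Fil_{i+1})$ as $(1:z)$ and $(1:z')$ in a $\varphi^f$-eigenbasis of $D_{\st,i}$, and put $\zeta_i=z'/z$. These cross-ratios are the Hodge parameters.

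\begin{theorem}\label{old}
For almost all $\gp$-old eigenforms, $\alpha\ne\alpha'$ and the $\zeta_i$ are defined and nonzero. The distribution of $\frac1T\big(\min\{v_p(\alpha),v_p(\alpha')\},(|v_p(\zeta_i)|)_i\big)$ converges to that of $\big(\frac12\sum_i(a_i-\ell_i),(\ell_i)_i\big)$ conditioned on $J=\emptyset$.
\end{theorem}

For $F=\QQ$ this is Gouv\^ea's law for $\bar r$.

\subsection*{Notations and normalizations}
Coefficients lie in a large finite extension of $\QQ_p$, with ring of integers $\calO$. Logarithms of real numbers are in base $p$. For a Laurent series, $|\sum y_mX^m|_\rho=\max_m|y_m|p^{m\rho}$. The letters $C,c$ denote positive constants. These, and all implied constants, do not depend on $T$ or on the eigenform.

\section{Recollection of overconvergent forms and their periods}\label{sec2}
In this section we collect the standard facts that we need, in a form that is uniform in $T$.

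\subsection{Overconvergent forms}\label{forms}
Let $B$ be the quaternion algebra over $F$ that is split at all finite places and at $\iota\in\{0,1\}$ real places, where $\iota\equiv g\pmod2$. Let $\mathsf K^p\mathsf K_p$ be the level $\Gamma_0(\gn\gp)$ for $B^\times/F^\times$, so that $\mathsf K_p=\Iw\times\mathsf K_p^\gp$. Let $\widetilde H$ be the completed homology in degree $\iota$ and tame level $\mathsf K^p$, localized at $\bar r$. Its Hecke algebra $(\TT,\gm)$ is a complete Noetherian local ring, and carries a lift $r$ of $\bar r$.

The group $B^\times/F^\times$ has no element of order $p$, because $\zeta_p+\zeta_p^{-1}\notin F$. Since $\bar r$ is absolutely irreducible, the localized homology with any finite coefficients vanishes outside degree $\iota$. Hence $\widetilde H$ is a finite projective $\calO[\![\mathsf K_p]\!]$-module (cf.\ \cite{GN}).

Let $\calW$ be the space of characters $\kappa$ of $\calO_K^\times$ that equal $\prod_i\sigma_i^{s_i}$ on $1+p\calO_K$, with $|s_i|\le1$. It is a union of $q-1$ closed polydiscs. We identify $\lambda\in\ZZ^f$ with $\prod_i\sigma_i^{\lambda_i}$, and put $h_i=2\lambda_i+1$. Let $A_\kappa$ be the Tate algebra in the variables $z_i$ ($i\in\ZZ/f$). A matrix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ over $\calO_K$, with $p\mid c$, $p\nmid d$ and $\det\gamma\ne0$, acts by
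\[(\phi|\gamma)(z)=\kappa\Big(\frac{(cz+d)^2}{p^{-v_p(\det\gamma)}\det\gamma}\Big)\,\phi\Big(\frac{az+b}{cz+d}\Big),\]
using $\sigma_i$ in the variable $z_i$. Let $V^\gp$ be the algebraic representation given by the weights of $\mathbf k$ away from $\gp$. Put
\[S_\kappa=\mathrm{Hom}_{\mathsf K_p}(\widetilde H,A_\kappa\otimes V^\gp).\]
It carries a compact operator $U=U_\gp$, and the definition makes sense over affinoids in $\calW$. By projectivity, $S_\kappa$ is a direct sum of $d$ eigenspaces of the diagonal Teichm\"uller torus $\FF_q^\times$ on $A_\kappa$. Here $d$ does not depend on $\kappa$, and $1\le d=O(T^{g-f})$.

Let $\calE_\kappa$ be the multiset of finite slope eigensystems $x=(r_x,\alpha_x)$ of $\TT[U]$ on $S_\kappa$. Put $s(x)=v_p(\alpha_x)\ge0$. For $\lambda\ge0$, the polynomials of degree $<h_i$ in each $z_i$ give a sub-multiset $\calE_\lambda^\cl$. By Jacquet--Langlands, it consists of $2^\iota$ copies of the eigensystems in $S_{\mathbf k}(\gn\gp)_{\bar r}$, where $k_{\sigma_i}=h_i+1$. For $S\subset\ZZ/f$, let $\lambda^S$ be obtained from $\lambda$ by replacing $h_i$ with $-h_i$ for $i\in S$.

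\begin{lemma}\label{basic}
\begin{enumerate}
\item For $H\ge1$, we have $\#\{x\in\calE_\kappa:s(x)\le H\}=O(dH^f)$.
\item For $0\le\lambda=O(T)$, we have $\#\calE^\cl_\lambda=\frac d{q-1}\prod_ih_i+O(dT^{f-1})$. Moreover $s(x)\le\sum_ih_i$ on $\calE_\lambda^\cl$.
\item For $\lambda\ge0$, we have $\calE_\lambda^\cl=\sum_S(-1)^{|S|}\calE_{\lambda^S}$, once the $U$-eigenvalues in the $S$-th term are multiplied by $\prod_{i\in S}p^{h_i}$.
\item There is an affinoid algebra $\calA_0$ over $\TT$, independent of $T$, to which the action of $\TT$ on all the $S_\kappa$ extends continuously, also in families.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The matrices occurring in $U$ have $p\mid a$ and $p\mid c$. So the rows of $U$ indexed by monomials of total degree $n$ are divisible by $p^{n/2}$. Now compare the Newton and Hodge polygons, as in \cite{Wan}.

(2) Among $q-1$ consecutive powers of $z_0$, each character of $\FF_q^\times$ occurs once. This gives the count. The two slopes of an old form add up to $\sum h_i$, and a new form has slope $\sum\lambda_i$.

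(3) Up to the stated power of $p$, the operator $(d/dz_i)^{h_i}$ intertwines the weights $\lambda^S$ and $\lambda^{S\cup\{i\}}$. On overconvergent functions, the resulting Koszul complex resolves the polynomials. Apply the exact functor $\mathrm{Hom}_{\mathsf K_p}(\widetilde H,-\otimes V^\gp)$ and take finite slope parts.

(4) A fixed open normal subgroup $\mathsf K'\subset\mathsf K_p$ acts trivially modulo $p$ on the standard lattices of all the $A_\kappa\otimes V^\gp$. The module $\widetilde H_{\mathsf K'}/p$ is finite, so it is killed by some $\gm^n$. Hence $\gm^n$ acts on $S_\kappa$ with norm at most $|p|$. Take $\calA_0=\TT[\gm^n/p]^\wedge[1/p]$.
\end{proof}

\subsection{$(\varphi,\Gamma)$-modules}\label{phigamma}
Extend the tautological character over $\calW$ to $K^\times$ by $p\mapsto1$. Let $\chi$ be the corresponding character of $G_K$, normalized so that $\chi_\lambda$ is crystalline with Hodge jumps $\lambda_i$. Put $V=r|_{G_K}\otimes\chi$, a representation over $\calA=\calA_0\widehat\otimes\calO(\calW)$. For $x\in\calE_\lambda^\cl$, local-global compatibility \cite{Sk} says the following: $V_x$ is semistable with Hodge jumps $\{0,h_i\}$; it has $N\ne0$ exactly when $x$ is $\gp$-new; and $\alpha_x$ is an eigenvalue of $\varphi^f$ on $\ker N$.

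By \cite{BC,KPX}, $V$ has a $(\varphi,\Gamma)$-module $D=\bigoplus_{j\in\ZZ/f}D_j$, compatible with base change and tensor products. Each $D_j$ is a rank two bundle on $\mathrm{Sp}\,\calA\times\{\rho_*\le\log|X|<0\}$, and we take $\rho_*>-1/(p-1)$. The Frobenius lies over $X\mapsto(1+X)^p-1$ and identifies $\varphi^*D_{j+1}$ with $D_j$. The derivative $\nabla$ of the action of $\Gamma$ gives a connection
\[L=\frac{X}{(1+X)\log(1+X)}\nabla\qquad\text{over the derivation }X\frac d{dX}.\]
Its poles $\zeta_{p^i}-1$ lie on the circles $\log|X|=\rho_i:=-1/(p^{i-1}(p-1))$. We call $\rho_i$ the $i$-th \emph{vertex} and $(\rho_i,\rho_{i+1})$ the $i$-th \emph{edge}. This edge has length $p^{-i}$.

We use Berger's comparison \cite{Be1,Be2} for semistable specializations of $V$ and $\chi$. It states that
\[D_\st=D[\log X,1/\log(1+X)]^\Gamma,\]
where $N$ is a fixed nonzero multiple of $d/d\log X$. No denominator is needed if the Hodge jumps are nonnegative. Read $\log X$ as the branch with $\log p=0$. Then for $y\in D_{\st,j}$,
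\begin{equation}\label{berger}
y\text{ vanishes to order}\ \ge h\text{ at }\zeta_{p^i}-1\iff\varphi^{-i}y\in\Fil^hD_{\st,i+j}.
\end{equation}
A priori these statements hold near $|X|=1$. They hold on the whole annulus for two reasons. The left inverse $\psi$ of $\varphi$ improves convergence, so the identity $u=\psi^f\varphi^fu$ extends each coefficient of a power of $\log X$ in turn. And $\varphi$ is \'etale, so it preserves orders of vanishing.

The next lemma is a version of Kisin's interpolation of periods \cite{Ki}.

\begin{lemma}\label{period}
Let $\kappa$ be an integer weight or the Gauss point of a closed polydisc in $\calW$, and let $x\in\calE_\kappa$. There are nonzero sections $v_j$ of $D_{j,x}$ such that $Lv_j=0$, $\varphi^fv_j=\alpha_xv_j$, and $\varphi v_{j+1}$ is a scalar multiple of $v_j$.
\end{lemma}
\begin{proof}
Consider the reduced eigenvariety of the spaces $S_\kappa$ \cite{Bu}. Points of small slope are classical by Lemma~\ref{basic}(3), so classical points are Zariski dense, as in \cite{Ch}. Twist $D$ by the unramified rank one module with $\varphi^f=U^{-1}$. By \cite[Theorems 4.4.3 and 4.4.5]{KPX}, the cohomology of the twist is computed locally by a perfect complex $P^0\to P^1\to P^2$, compatibly with base change.

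The first map is not injective at classical points, so it is not injective at any point. This settles integer weights. It also gives a nonzero invariant section over every reduced irreducible affinoid piece. A point above a Gauss point lies in no proper Zariski closed subset of its piece, so this section is nonzero there. The section extends to the whole annulus because $v_j=\alpha_x\psi^fv_j$.
\end{proof}

We fix such sections for each $x$ and call them its \emph{periods}.

\subsection{Settings}\label{settings}
It suffices to prove our theorems along subsequences. From now on $\lambda=\lambda(T)\in\ZZ^f$ is a sequence of weights, of arbitrary signs, which is $O(T)$ and converges in $\calW$. For an integer $t\ge0$, let $\calB_t$ be the polydisc of radius $p^{-t}$ about $\lambda$. Write $\calE_t$ for the multiset at its Gauss point, and put $\calE_\infty=\calE_\lambda$. We only use $t\ge t_0:=\lceil\frac12\log T\rceil$.

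Fix a large multiple $i_0$ of $f$ and a rational point $\rho^\circ$ of the $i_0$-th edge. All $\rho$ will lie in a fixed compact interval, which has $10f$ edges on each side of $\rho^\circ$. A few statements need a margin of $f$ edges at its ends, and we shrink it accordingly.

Choose a fixed polydisc $\calB$ about the limit of $\lambda$, so small that the components of the $(\varphi,\Gamma)$-module of $\chi$ are free over $\calB$ times our closed annulus. This is possible, because a generator of one fiber extends to a neighborhood. Let $\omega$ be a generator of $\det D_j$ defined over $\calB$. Let $\calG$ be a finite set of generators of $D_j$. Define
\[u\wedge u'=[u,u']\,\omega,\qquad\|u\|_\rho=\max_{e\in\calG}|[u,e]|_\rho.\]
The functions $[e,e']$ generate the unit ideal. So at each $(x,\rho)$, the norm is comparable, with uniform constants, to the sup norm in a basis taken from $\calG$. Consequently, for meromorphic sections at any point $x$,
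\begin{equation}\label{norms}
|[u,u']|_\rho\le C\|u\|_\rho\|u'\|_\rho,\qquad\|Lu\|_\rho\le C\|u\|_\rho,\qquad\log\|\varphi u\|_{\rho/p}=\log\|u\|_\rho+O(1).
\end{equation}
The norms are likewise compatible with tensor products, up to bounded factors.

\section{Exponents and an analytic technique}\label{sec3}
In this section we define the exponents and construct analytic functions that detect them (Proposition~\ref{detect}). Keep the settings of \S\ref{settings}.

\subsection{The exponents}
For a nonzero section $v$, put $b_v(\rho)=\log\|v\|_\rho$. This function is convex and piecewise linear. Its one-sided derivatives are integers, which we call the \emph{indices} of $v$. Write the crystalline period of $\det D_j$ at $\lambda$ as $y\omega$, and put $w_j(\rho)=\log|y|_\rho$. By \eqref{berger}, $w_j$ is linear on each edge, and its derivative jumps by $p^{i-1}(p-1)h_{i+j}$ at $\rho_i$. Let $n_j\in\ZZ$ be its derivative on the $i_0$-th edge.

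\begin{definition}
For $x\in\calE_t$, let $m_j(x)$ be the right derivative of $b_{v_j}$ at $\rho^\circ$. The \emph{exponents} of $x$ (relative to $\lambda$) are $\ell_j(x)=p^{-i_0}|n_j-2m_j(x)|$.
\end{definition}

\begin{lemma}\label{size}
The indices of $v_j$ lie in $[c\,s(x)-C,\ Cs(x)+C]$. Moreover $\Theta(p^{-i_0}n)=h+O(1)$. In particular, $\ell(x)=O(T)$ if and only if $s(x)=O(T)$.
\end{lemma}
\begin{proof}
By \eqref{norms}, $b_{v_j}(\rho/q)-b_{v_j}(\rho)=s(x)+O(1)$. By convexity, an index at $\rho$ lies between the difference quotients on $[q\rho,\rho]$ and $[\rho,\rho/q]$. This proves the first claim. Similarly, $w_{j-1}(\rho/p)-w_j(\rho)$ is constant up to $O(1)$. So $w_j$ has derivative $n_{j-1}/p+O(1)$ on the edge $i_0-1$. The jump at $\rho_{i_0}$ gives $n_j-n_{j-1}/p=p^{i_0-1}(p-1)h_j+O(1)$.
\end{proof}

\subsection{Polynomials in the connection}
Fix $j$, and omit it from the notation. Fix compact subintervals $\calI\subset\calI'$ of the $i_0$-th edge with rational endpoints, with $\rho^\circ$ interior to $\calI$ and $\calI$ interior to $\calI'$.

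We first change $\omega$ over $\calB_{t_0}\times\calI'$, by a function of Gauss norm $1$ at every $\rho$, so that
\begin{equation}\label{theta}
L\omega=\theta\omega,\qquad\theta\in\calO(\calB_{t_0}),\qquad\theta(\lambda)=-n,\qquad|\theta+n|\le Cp^{-t_0}.
\end{equation}
To do this, write the period at $\lambda$ as a constant times $X^ny_0\,\omega$ with $|y_0|_\rho=1$, and replace $\omega$ by $y_0\omega$. Then $L\omega/\omega=\sum_m\theta_mX^m$ equals $-n$ at $\lambda$. Its difference from its value at $\lambda$ was not affected by this change. So that difference is $O(p^{-t_0})$ over $\calB_{t_0}$, on an annulus slightly wider than $\calI'$. Now multiply $\omega$ by $\exp(-\sum_{m\ne0}\theta_mX^m/m)$, and take $\theta=\theta_0$.

The norms $\|\cdot\|_\rho$ are unchanged, and
\begin{equation}\label{leibniz}
X\tfrac d{dX}[u,u']=[Lu,u']+[u,(L-\theta)u'].
\end{equation}
Put $M=\lceil T^{1.1}\rceil$ and $R=\lceil T^{0.9}\rceil$.

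\begin{lemma}\label{DR}
Let $x\in\calE_t$ and $\rho\in\calI'$. Let $Q$ be an integer-valued polynomial of degree at most $5M$. Then $Q(-L)$ and $Q(L-\theta)$ have operator norm at most $p^{CT^{0.6}}$ for $\|\cdot\|_\rho$.
\end{lemma}
\begin{proof}
If $v_p(\epsilon)\ge a\in\ZZ_{\ge0}$, then $(1+Y)^\epsilon$ converges and is bounded by $1$ for $v_p(Y)>1/(p^a(p-1))$. So \eqref{theta} gives $|\binom{\pm\theta}s|\le\mu^{-s}$ for all $s\ge0$, where $\log\mu=-Cp^{-t_0}$.

Since $x$ has a period, $D_x$ is an extension of $\det D_x$ by the trivial connection. Its solutions at the generic point of radius $p^\rho$ therefore converge in radius $\mu p^\rho$. For a rank two system $Y'=GY$ with this property, write $Y^{(s)}=G_sY$. The theorem of Dwork--Robba (\cite{DR}, \cite[Chapter IV, \S3]{DGS}) states that
\[|X^sG_s/s!|_\rho\le s\,\mu^{-s}\max\{1,|XG|_\rho\}\qquad(s\ge1).\]
By \eqref{norms} and the Leibniz rule, $\binom Ls=\frac{X^s}{s!}(\frac d{dX})^s$ has norm at most $Cs\mu^{-s}$. Finally, $Q(-L)$ is a $\ZZ$-linear combination of the $\binom Ls$, and $Q(L-\theta)$ is one of the $\binom Ls\binom{-\theta}{s'}$, with $s+s'\le5M$. As $Mp^{-t_0}=O(T^{0.6})$, the lemma follows.
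\end{proof}

A \emph{window} is a subset $W\subset\ZZ\cap[-2M,2M]$ that is stable under $m\mapsto n-m$ and is a disjoint union of at most three intervals $[a,b]$ of integers. Put
\[Q_W(Y)=\prod_{[a,b]}\binom{Y-a}{b-a+1},\qquad P_W=Q_W(-L)\,Q_W(L-\theta),\qquad\Psi_W(x,\rho)=\max_{e\in\calG}\log\|P_We\|_\rho.\]
The polynomial $Q_W$ vanishes on $W$. By Kummer's theorem, $v_p(Q_W(m))=O(\log T)$ for integers $m=O(M)$ outside $W$. Call a nonzero horizontal section of $D_x$ on the $i_0$-th edge \emph{moderate} if its indices on $\calI$ lie in $[-M,M]$.

\begin{proposition}\label{detect}
Let $T$ be large and let $x\in\calE_t$, where $t_0\le t\le\infty$.
\begin{enumerate}
\item We have $\Psi_W(x,\rho)\le CT^{0.6}$ on $\calI'$.
\end{enumerate}
Suppose moreover that $m$ is an index at $\rho\in\calI$ of a moderate section $v$.
\begin{enumerate}\setcounter{enumi}{1}
\item If $m\notin W$, then $\Psi_W(x,\rho)\ge-C\log T$.
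\item If $W$ contains all integers within $2R$ of $m$, then $\Psi_W(x,\cdot)\le-cT^{0.7}$ on $\calI$.
\item If $m'$ is an index on $\calI$ of any moderate section, then $\big||n-2m|-|n-2m'|\big|\le4R$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) follows from Lemma~\ref{DR}. Write $Q=Q_W$ and $[v,e]=\sum_ly_{e,l}X^l$. By \eqref{leibniz}, the map $u\mapsto[v,u]$ carries $L-\theta$ to $X\frac d{dX}$. Hence
\[[v,P_We]=\sum_lQ(l)\,Q(-l-\theta)\,y_{e,l}X^l.\]
For some $e$ we have $|y_{e,m}|p^{m\rho}=\|v\|_\rho$. Also $|Q(-m-\theta(x))|\ge|Q(n-m)|$, because a Gauss norm dominates the value at the center. If $m\notin W$, then $n-m\notin W$, and (2) follows from \eqref{norms}.

Next cut $\calI$ into $\lceil8M/R\rceil$ equal pieces. Inside one of them, the index of $v$ varies by at most $R/4$. Let $\rho'$ be its midpoint and $m_1$ an index at $\rho'$. The piece has length at least $cT^{-0.2}$. Evaluating at its two ends gives
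\begin{equation}\label{decay}
|y_{e,l}|p^{l\rho'}\le p^{-cT^{0.7}}\|v\|_{\rho'}\qquad\text{whenever }|l-m_1|\ge R/2.
\end{equation}

\emph{Claim. If $W$ contains all integers within $R$ of $m_1$, then $\Psi_W(x,\cdot)\le-cT^{0.7}$ on $\calI$.}

For $|k|\le R/2$, put $u_{e,k}=Q(L-\theta)(X^ke)$. Then $[v,u_{e,k}]=\sum_lQ(l+k)y_{e,l}X^{l+k}$, and the terms with $|l-m_1|\le R/2$ vanish. By \eqref{decay} and Lemma~\ref{DR},
\[|[v,u_{e,k}]|_{\rho'}\le p^{k\rho'-cT^{0.7}}\|v\|_{\rho'},\qquad\|u_{e,k}\|_{\rho'}\le p^{k\rho'+CT^{0.6}}.\]
In rank two we have the identity $[u,u']v=[v,u']u-[v,u]u'$. After decreasing $c$, it gives
\[|[u_{e,0},u_{e',k}]|_{\rho'}\le p^{k\rho'-cT^{0.7}}.\]
By \eqref{leibniz}, the operators $-L$ and $L-\theta$ are adjoint for the constant term of $[\ ,\ ]$. So $[u_{e,0},u_{e',k}]$ and $X^k[P_We,e']$ have the same constant term. Thus the terms of $[P_We,e']$ of degree in $[-R/2,R/2]$ have norm at most $p^{-cT^{0.7}}$ at $\rho'$. The other terms have norm at most $p^{CT^{0.6}-cR}$, by (1) at the ends of $\calI'$. Hence $\Psi_W(x,\rho')\le-cT^{0.7}$. The function $\Psi_W(x,\cdot)$ is convex and satisfies (1) on $\calI'$, so the Claim follows with a smaller $c$.

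Apply the Claim to the window $W_1$ of integers within $R$ of $m_1$ or of $n-m_1$. By (2), every index on $\calI$ of every moderate section lies in $W_1$. This gives (4). In the situation of (3), $m$ is within $R$ of $m_1$ or of $n-m_1$. As $W$ is symmetric, the Claim applies to $W$.
\end{proof}

\begin{corollary}\label{speed}
Let $x\in\calE_\lambda$ with $s(x)=O(T)$.
\begin{enumerate}
\item On any fixed compact subinterval of the $i$-th edge, $|(w_0-2b_{v_0})'|=p^i\ell_i(x)+o(T)$.
\item If $x'\in\calE_{\lambda^S}$ has $r_{x'}=r_x$ and $s(x')=O(T)$, then $\ell(x')=\ell(x)+o(T)$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Proposition~\ref{detect}(4), every moderate section $v$ of $D_{j,x}$ satisfies
\begin{equation}\label{twoslopes}
|(w_j-2b_v)'|=p^{i_0}\ell_j(x)+O(R)\qquad\text{on }\calI.
\end{equation}
(1) By \eqref{norms}, the functions $(w_0-2b_{v_0})(\rho)$ and $(w_i-2b_{v_i})(p^{i-i_0}\rho)$ differ by a constant and $O(1)$. Both are concave on the edge. So \eqref{twoslopes} gives the assertion, except on an interval of length $o(1)$ around the point where the derivative changes sign. Statement (1) is to be read with this exception, which disappears in the limits of \S\ref{sec5}.

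(2) We have $V_{x'}=V_x\otimes\chi_{\lambda^S}\chi_\lambda^{-1}$. Multiplying $v_j$ by the period of this crystalline character gives a moderate section for $x'$. This changes $w_j-2b_v$ only by a constant and $O(1)$. The total variation of a concave function on $\calI$ then changes by $O(1)$. Now use \eqref{twoslopes} for $x$ and for $x'$.
\end{proof}

\section{Variation and equidistribution of the exponents}\label{sec4}
In this section we compare the exponents at $\lambda$ with those at the Gauss point of a disc of radius about $T^{-1/2}$. Such a disc contains integer weights of size $O(T)$ in every direction, and this will determine the distribution.

\subsection{Variation with the weight}
For $\psi\in C_c(\RR^f)$ and a multiset $\calE$ of eigensystems, put
\[\langle\calE,\psi\rangle=\frac{q-1}{dT^f}\sum_{x\in\calE}\psi(\ell(x)/T).\]
This is bounded for $\calE=\calE_t$, by Lemmas~\ref{basic}(1) and~\ref{size}.

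\begin{proposition}\label{conserve}
We have $\langle\calE_\infty,\psi\rangle-\langle\calE_{t_0+1},\psi\rangle\to0$.
\end{proposition}
\begin{proof}
Let $Z=\prod_jZ_j$ be a box whose points are $O(T)$, and let $Z^+$ be its $4R$-neighborhood for the sup norm. Put $N_t(Z)=\#\{x\in\calE_t:\ell(x)\in Z\}$. Define the windows
\[W_j=\{m:\ |n_j-2m|\le3M,\ \ p^{-i_0}|n_j-2m|\notin Z_j\}.\]
Put $A=\lceil T^{0.4}\rceil$. With $C$ as in Proposition~\ref{detect}(1), set
\[\Phi(x)=A\sum_j\big(\Psi_{W_j}(x,\rho^\circ)-CT^{0.6}\big)-s(x)\le0.\]
If $\ell(x)\in Z$, then $\Phi(x)\ge-C'T$, by Proposition~\ref{detect}(2) and Lemma~\ref{size}. If $\ell(x)\notin Z^+$, then $\Phi(x)\le-\tau_1$, where $\tau_1=c'T^{1.1}$. Indeed, either $s(x)\ge cM$, or the periods are moderate and Proposition~\ref{detect}(3) applies for some $j$.

Put $G(\tau,t)=\sum_{x\in\calE_t}\max\{0,\tau+\Phi(x)\}$. We have shown that
\begin{equation}\label{sandwich}
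(\tau-C'T)N_t(Z)\le G(\tau,t)\le\tau N_t(Z^+)\qquad(0\le\tau\le\tau_1).
\end{equation}

The function $G$ is the logarithm of a Gauss norm. To see this, form the products over $j$ of one Laurent coefficient of one $[P_{W_j}e,e']$, rescaled to the radius $\rho^\circ$. They form a null sequence $(c_\nu)$ in $\calA_0\widehat\otimes\calO(\calB_{t_0})$, and $\sum_j\Psi_{W_j}(x,\rho^\circ)=\log\max_\nu|c_\nu(x)|$. Put $c(Y)=\sum_\nu c_\nu Y^\nu$. By Lemma~\ref{basic}(4), the Fredholm determinant $\det(1-Y'c(Y)^AU)$ is analytic on $\calB_{t_0}\times\{|Y|\le1\}$ and entire in $Y'$. At a weight $\kappa$ it equals $\prod_{x\in\calE_\kappa}(1-Y'c(x,Y)^A\alpha_x)$. Taking its Gauss norm on $\calB_t$, with $|Y|=1$ and $\log|Y'|=\tau-fACT^{0.6}$, we find
\begin{equation}\label{gauss}
G(\tau,t_0+u)=\sup_{a,b\in\ZZ_{\ge0}}(g_{ab}+a\tau-bu),\qquad G(\tau,\infty)=\sup_a(g_{a0}+a\tau),
\end{equation}
for some $g_{ab}\in\RR\cup\{-\infty\}$. We draw three conclusions.

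First, $G(\tau_1,\infty)\le G(\tau_1,t_0+1)$. So $N_\infty(Z)\le(1+o(1))N_{t_0+1}(Z^+)$.

Second, $G$ is convex and $G(0,t_0)=0$. For $\Lambda=\lceil T^{0.05}\rceil$, this gives $G(\tau_1/\Lambda,t_0+u)\le G(\tau_1,t_0+\Lambda u)/\Lambda$. As $T=o(\tau_1/\Lambda)$, we deduce from \eqref{sandwich} that
\[N_{t_0+u}(Z)\le(1+o(1))N_{t_0+\Lambda u}(Z^+).\]

Third, $G(\tau_1,t_0)=O(\tau_1dT^f)=O(T^{g+2})$. For $u\ge T^{g+3}$, the terms with $b\ge1$ in \eqref{gauss} are therefore negative at $\tau=\tau_1$. Since $G\ge0$, we get $G(\tau_1,t_0+u)=G(\tau_1,\infty)$. So $N_{t_0+u}(Z)\le(1+o(1))N_\infty(Z^+)$.

Starting from $u=1$, apply the second conclusion $20(g+3)$ times, enlarging the box each time, and then apply the third. This gives $N_{t_0+1}(Z)\le(1+o(1))N_\infty(Z')$, where $Z'$ is an $O(R)$-neighborhood of $Z$. Since $R=o(T)$, this and the first conclusion show that any joint subsequential limits of the two measures agree on all closed boxes.
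\end{proof}

\subsection{Equidistribution of the exponents}
For a vector $\xi$, write $\mathrm{abs}(\xi)=(|\xi_i|)_i$.

\begin{theorem}\label{exponents}
Suppose that $h/T\to a\in\RR_{>0}^f$. Then the distribution of $\ell(x)/T$, for $x\in\calE_\lambda^\cl$, converges to that of $\ell$ in Definition~\ref{law}.
\end{theorem}
\begin{proof}
For $S\subset\ZZ/f$, let $x$ run over the eigensystems at the Gauss point of the polydisc of radius $p^{-t_0-1}$ about $\lambda^S$. Give mass $(q-1)/(dT^f)$ to each point $\Theta(p^{-i_0}m(x))/T$. Along a subsequence, these measures converge vaguely to a measure $\nu_S$. By Lemmas~\ref{size} and~\ref{basic}(1), $\nu_S$ is supported on a cone
\[\calC=\Theta\{\xi\ge0:\ \min\xi_i\ge c\max\xi_i\},\]
and gives mass $O(\epsilon^f)$ to the ball of radius $\epsilon$ about $0$.

Let $a'\in\RR^f_{>0}$ be arbitrary. Let $a'_S$ be the vector that agrees with $a'$ on $S$ and is zero elsewhere. Since $p^{t_0}=o(T)$, there are weights $\lambda'\equiv\lambda\pmod{(q-1)p^{t_0+1}}$ with $h'/T\to a'$. They define the same polydiscs, and hence the same $\nu_S$. Combine Lemma~\ref{basic}(3), Corollary~\ref{speed}(2), Proposition~\ref{conserve} for each $\lambda'^S$, and the formula for $n$ in Lemma~\ref{size}. The result is
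\begin{equation}\label{euler}
\lim\,\langle\calE^\cl_{\lambda'},\psi\rangle=\sum_S(-1)^{|S|}\int\psi\big(\mathrm{abs}\,\Theta^{-1}(2y+2a'_S-a')\big)\,d\nu_S(y).
\end{equation}

Let $\Upsilon\in C_c^\infty(\RR^f)$ be constant near $0$. Take $a'$ small, and take $\psi(\ell)=\Upsilon((\Theta\ell+a')/2)$. For $y\in\calC$, the integrand in \eqref{euler} equals $\Upsilon(y+a'_S)$. Indeed, if $|y|\ge C|a'|$, then $\Theta^{-1}(2y+2a'_S-a')$ has positive entries; otherwise both expressions equal $\Upsilon(0)$. Classical points have $\ell(x)/T=O(|a'|)$, by Lemmas~\ref{basic}(2) and~\ref{size}. So the dimension formula evaluates the left side, and
\[\sum_S(-1)^{|S|}\int\Upsilon(y+a_S')\,d\nu_S(y)=\Upsilon(0)\prod_ia_i'.\]
Differentiate once in each $a'_i$ and let $a'\to0$. Only $S=\ZZ/f$ survives. Writing $\nu=\nu_{\ZZ/f}$, we get
\begin{equation}\label{fundamental}
(-1)^f\int\partial_1\cdots\partial_f\Upsilon\,d\nu=\Upsilon(0).
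\end{equation}

This identity extends to all $\Upsilon\in C_c^\infty(\RR^f)$. Indeed, cutting off $\Upsilon-\Upsilon(0)$ to the ball of radius $\epsilon$ gives a function with $f$-th derivatives $O(\epsilon^{1-f})$, which contributes $O(\epsilon)$.

Now take $\Upsilon(y)=\int_{y'\ge y}\phi(y')\,dy'$ with $\phi\in C_c^\infty(\RR^f)$. Its support meets $\calC$ in a compact set, because $\Theta^{-1}$ has nonnegative entries. So \eqref{fundamental} applies, and shows that $\nu$ is Lebesgue measure on $\RR^f_{\ge0}$.

The same holds for every $\nu_S$: repeat the argument with nonnegative weights congruent to $\lambda^{S^c}$, where $S^c$ is the complement of $S$. By inclusion and exclusion, \eqref{euler} for $\lambda'=\lambda$ now reads
\[\lim\,\langle\calE_\lambda^\cl,\psi\rangle=\int_{\prod_i[0,a_i]}\psi\big(\mathrm{abs}\,\Theta^{-1}(2y-a)\big)\,dy.\]
Dividing by the total mass $\prod_ia_i$ proves the theorem.
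\end{proof}

\section{Slopes of the $\calL$-invariants}\label{sec5}
In this section we recover the $\calL$-invariants from the exponents, and deduce the main results.

\subsection{Statement of the local result}
Call $\ell\in\RR_{>0}^f$ \emph{generic} if
\[|p\ell_i-\ell_{i-1}|<(p-1)a_i\ne p\ell_i+\ell_{i-1}\quad\text{for all }i,\]
and the $\ell_i$ satisfy no nontrivial linear relation with coefficients in $\{0,\pm1\}$. This is an open condition, and it holds almost surely in Definition~\ref{law}.

\begin{theorem}\label{local}
Suppose that $h/T\to a$. Let $x\in\calE_\lambda^\cl$ be a sequence such that $\ell(x)/T$ tends to a generic $\ell$. Then for large $T$, the form $x$ is $\gp$-new if and only if $J\ne\emptyset$. Moreover:
\begin{enumerate}
\item If $J\ne\emptyset$, then $-v_p(\calL_{i+1}-p\calL_i)/T\to\Delta_i$ and $-v_p(\calL_i)/T\to\Delta$.
\item If $J=\emptyset$, then $|v_p(\alpha/\alpha')|/T\to\sum_i\ell_i$ and $|v_p(\zeta_i)|/T\to\ell_i$.
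\end{enumerate}
\end{theorem}

\subsection{The second solution}
We may pass to subsequences, and assume that $x$ is always new or always old. Work in $D_{0,x}$ over $\CC_p$. Put $v=v_0$ and $\alpha=\alpha_x$, and let $\alpha'$ be the other eigenvalue of $\varphi^f$. Complete $v$ to a basis $v,v'$ of $D_{\st,0}$. In the new case we take $v'$ to be an eigenvector, with eigenvalue $\alpha'=q\alpha$. By \S\ref{phigamma},
\[v'=u-\e v\log X,\qquad Lu=\e v,\qquad Nv'=c_0\e v.\]
Here $u$ is a section of $D_{0,x}$, and $c_0\neq0$ is a fixed constant. The scalar $\e$ vanishes exactly in the old case. For $z\in\CC_p$, put
\[b=b_v,\qquad w=\log|[v,u]|_\rho,\qquad\delta=w-2b,\qquad\beta_z=\log\|u+zv\|_\rho-b.\]
Up to a constant, $w$ is $w_0$. We scale $v'$ so that $\delta(\rho^\circ)=O(1)$. The functions $b$ and $\delta$ are $C_0T$-Lipschitz for some $C_0$, and \eqref{norms} gives
\begin{equation}\label{periodic}
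\beta_z\ge\delta-C,\qquad\delta(\rho/q)=\delta(\rho)+v_p(\alpha'/\alpha)+O(1).
\end{equation}
For an integer $i$, write $\varphi^i(\Fil_i)=\langle v'+z_iv\rangle$, with $z_i=\infty$ for the line $\langle v\rangle$. In the new case, the relation $N\varphi=p\varphi N$ gives
\begin{equation}\label{zi}
z_i=c_0\e\,p^{-i}\calL_i.
\end{equation}

\begin{lemma}\label{second}
We have $\log|\e|\le\delta+C$. Uniformly in $z$, the function $\beta_z$ is $O(T)$-Lipschitz, and it is locally constant wherever $\beta_z-\delta>\log T+C$.
\end{lemma}
\begin{proof}
Let $\rho$ be irrational. Choose $e\in\calG$ with $|[v,e]|_\rho=\|v\|_\rho$. Then
\[u=\phi v+u',\qquad\phi=\frac{[u,e]}{[v,e]},\qquad u'=\frac{[v,u]}{[v,e]}\,e,\qquad\|u'\|_\rho\le Cp^\delta\|v\|_\rho.\]
Applying $L$ gives $|X\phi'-\e|_\rho\le Cp^\delta$. The function $\phi$ has a Laurent expansion near the circle of radius $p^\rho$. The constant term of $X\phi'-\e$ is $-\e$, which proves the first claim.

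Suppose that $\beta_z$ has derivative $m\ne0$ at $\rho$. If $\beta_z-\delta$ exceeds a suitable constant, then $\beta_z=\log|\phi+z|$ near $\rho$. So $X^m$ is the dominant term of $\phi+z$, and the bound on $X\phi'$ gives $v_p(m)\ge\beta_z-\delta-C$. As $m$ is a nonzero integer, we obtain in all cases
\begin{equation}\label{divisible}
\beta_z'=0\qquad\text{or}\qquad|\beta_z'|\ge c\,p^{\beta_z-\delta},
\end{equation}
where the absolute value is the real one.

Suppose that the convex function $b+\beta_z$ has derivative greater than $3C_0T$ at some point. To the right of that point, $E=\beta_z-\delta$ satisfies $E'\ge\beta_z'/2\ge\max\{C_0T,\,cp^E\}$. Since $E\ge-C$, it becomes infinite within distance $O(T^{-1}\log T)$. This is impossible away from the ends of our interval. Negative derivatives are treated in the same way. So $\beta_z'=O(T)$, and \eqref{divisible} gives the last claim.
\end{proof}

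\subsection{Passage to the limit}
Along a subsequence, $\delta/T$, $\beta_{z_i}/T$ and $\log|\e|/T$ converge to limits $\bar\delta$, $\bar\beta_i$ and $\bar\e\in[-\infty,0]$. If $z_i=\infty$ or $\beta_{z_i}/T\to\infty$, we regard $\bar\beta_i$ as the constant function $+\infty$. In the second case $\beta_{z_i}$ is indeed constant, by Lemma~\ref{second}. Put $\gamma_i=2\bar\beta_i-\bar\delta$, or $\gamma_i=-\bar\delta$ if $\bar\beta_i=\infty$. Also put
\[A_i=p^i\ell_i,\qquad H_i=p^{i-1}(p-1)a_i.\]
By genericity, $|A_i-A_{i-1}|<H_i\neq A_i+A_{i-1}$. Moreover $i\in J$ if and only if $A_i+A_{i-1}<H_i$. We record three properties.
\begin{itemize}
\item[(a)] On the $i$-th edge, $\bar\delta$ is concave with derivative $\pm A_i$, by Corollary~\ref{speed}(1). Its derivative jumps by at most $H_i$ at $\rho_i$, because $b$ is convex. Also $\bar\delta\ge\bar\e$.
\item[(b)] We have $\bar\beta_i\ge\bar\delta$, and $\bar\beta_i$ is locally constant where the inequality is strict. So on an interval where $\bar\delta$ is linear, $\bar\beta_i$ is the maximum of $\bar\delta$ and a constant.
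\item[(c)] On the $l$-th edge, $\gamma_i$ has derivative $\pm A_l$, by (b). It is convex there, because $2\beta_z-\delta=2\log\|u+zv\|-w$.
\end{itemize}
The Hodge filtration enters through the following lemma.

\begin{lemma}\label{vertex}
If $\bar\beta_i(\rho_i)>\bar\e$, then $i\notin J$, and $\gamma_i$ increases away from $\rho_i$ on both sides.
\end{lemma}
\begin{proof}
We show that the derivative of $\gamma_i$ jumps by at least $H_i$ at $\rho_i$. By (c) the jump is $\pm A_i\pm A_{i-1}$. So both signs must be positive and $i\notin J$, as required.

Let $\Pi$ be the minimal polynomial of $\varpi=\zeta_{p^i}-1$, of degree $k=p^{i-1}(p-1)$. The function $w-h_i\log|\Pi|_\rho$ is linear near $\rho_i$. If $z_i=\infty$, then $\Pi^{h_i}$ divides $v$ by \eqref{berger}. So $b-w$ is convex near $\rho_i$, which gives the bound.

Suppose that $z_i$ is finite. Since $\Pi$ is Eisenstein with constant term $p$, the element $Y=1+X^k/p$ is congruent to $\Pi/p$ modulo $\varpi$ in $\calO_{\CC_p}[X/\varpi]$. In the quotient by $(\Pi/p)^{h_i}$, which is finite free, $Y^\nu$ is therefore divisible by $\varpi^{\nu-h_i}$ for $\nu\ge h_i$. Near the roots of $\Pi$ we have $\log X=-\frac1k\sum_\nu Y^\nu/\nu$. Hence $\log X$ agrees to order $h_i$ at these roots with a polynomial $P$ of degree less than $kh_i$, with $|P|_{\rho_i}=O(T)$. In particular
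\[\log|P|_\rho\le C\log T+CT|\rho-\rho_i|.\]
By \eqref{berger}, the section $u+z_iv-\e Pv$ is divisible by $\Pi^{h_i}$. By the hypothesis and Lemma~\ref{second}, it has the same norm as $u+z_iv$ on a neighborhood of $\rho_i$ that does not depend on $T$. So $\log\|u+z_iv\|-w$ is convex there. Twice this function is $2\beta_{z_i}-\delta-w$, which gives the bound.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
If $i\in J$, then Lemma~\ref{vertex}, (a) and (b) give
\begin{equation}\label{marked}
\bar\beta_i(\rho_i)=\bar\delta(\rho_i)=\bar\e.
\end{equation}
So $\rho_i$ is a global minimum of $\bar\delta$, and $\bar\beta_i=\bar\delta$ near it. If $i\notin J$, then the bound on the jump in (a) shows that $\rho_i$ is not a local minimum of $\bar\delta$. So $\bar\delta(\rho_i)>\bar\e$, and Lemma~\ref{vertex} applies.

Thus the local minima of $\bar\delta$ are exactly the vertices in $J$. For every $i$, the function $\gamma_i$ increases away from $\rho_i$ on both sides. By (c), it is then linear on both adjacent edges. By (b), we also see that $\bar\beta_i(\rho_i)=\bar\delta(\rho_i)$, unless $\rho_i$ is a local maximum of $\bar\delta$.

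We will use one consequence of the ultrametric inequality:
\begin{equation}\label{ultra}
\beta_z(\rho)>\beta_{z'}(\rho)\ \Longrightarrow\ \log|z-z'|=\beta_z(\rho).
\end{equation}

\emph{The new case.} By \eqref{periodic}, $\bar\delta$ is invariant under $\rho\mapsto\rho/q$. The $i$-th edge has length $p^{-i}$. So by (a), $\bar\delta$ descends to a function with derivative $\pm1$ on the circle of Definition~\ref{law}. It has a minimum, so $J\ne\emptyset$. By \eqref{marked}, $\bar\delta-\bar\e$ is the distance to $J$.

By genericity, no vertex is a local maximum. Hence $\bar\beta_i(\rho_i)=\bar\delta(\rho_i)$ for all $i$, and in particular $\calL_i\ne\infty$. Since $\gamma_i$ and $\gamma_{i+1}$ are linear on the $i$-th edge,
\[\bar\beta_i(\rho_{i+1})=\bar\beta_{i+1}(\rho_i)=\tfrac12\big(\bar\delta(\rho_i)+\bar\delta(\rho_{i+1})+\ell_i\big)=\bar\e+\Delta_i.\]
This exceeds at least one of $\bar\beta_i(\rho_i)$ and $\bar\beta_{i+1}(\rho_{i+1})$. By \eqref{ultra}, $\log|z_{i+1}-z_i|/T\to\bar\e+\Delta_i$. By \eqref{zi}, this is the first assertion of (1).

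By genericity, exactly one $\Delta_i$ equals $\Delta$. So the sum
\[(q^{-1}-1)z_i=\sum_{l=i}^{i+f-1}(z_{l+1}-z_l)\]
has a unique dominant term. This gives the second assertion.

\emph{The old case.} Here $\bar\e=-\infty$, so $J=\emptyset$ by \eqref{marked}. The function $\bar\delta$ has no local minimum, and the sign of its derivative is periodic. So it is strictly monotone, and \eqref{periodic} gives $|v_p(\alpha/\alpha')|/T\to\sum_i\ell_i>0$.

We may therefore take $v'$ to be an $\alpha'$-eigenvector. Then $\beta_z-\delta$ for $z=0$ is periodic up to $O(1)$. If its normalized limit were positive at a point, then Lemma~\ref{second} would make the limit of $\beta_0/T$ constant on the side where $\bar\delta$ is smaller. This contradicts periodicity. So $\beta_0/T\to\bar\delta$.

On the side of $\rho_i$ where $\bar\delta$ decreases, $\gamma_i$ increases. So $\bar\beta_i$ is constant there, equal to $\bar\delta(\rho_i)$. By \eqref{ultra}, $\log|z_i|/T\to\bar\delta(\rho_i)$. Since $\zeta_i^{\pm1}=z_{i+1}/z_i$, this proves (2). \qed

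\subsection{Proof of Theorems \ref{main} and \ref{old} and of Corollary \ref{rigid}}
Theorem~\ref{local} holds for all sequences. So its conclusions hold uniformly for $\ell(x)/T$ in any compact set of generic vectors. On the generic set, $J$ is locally constant and the $\Delta_i$ are continuous. By Theorem~\ref{exponents}, such compact sets account for a proportion of $\calE^\cl_\lambda$ arbitrarily close to $1$.

The event $J\ne\emptyset$ occurs near $\xi=0$, and the event $J=\emptyset$ occurs near $\xi=\Theta^{-1}a$. So both have positive probability, and conditioning on them gives the two theorems. For Theorem~\ref{old} we also use $v_p(\alpha\alpha')=\sum_ih_i$. Finally, almost surely $\Delta_i<\Delta$ for all but one $i$, which gives Corollary~\ref{rigid}. \qed

\section{Further analysis of primes of degree two}
In this section we prove Corollary~\ref{quad}. Take $f=2$, $T=k$ and $a_0=a_1=1$. Put $(x,y)=\ell/(p-1)$. By symmetry we may assume that $x\le y$. Consider the points
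\[P_0=(0,0),\quad P_1=\Big(0,\frac1p\Big),\quad P_2=\Big(\frac1{p+1},\frac1{p+1}\Big),\quad P_3=\Big(\frac{p-1}{p^2+1},\frac{p+1}{p^2+1}\Big).\]
The region where $J\ne\emptyset$ consists of two triangles. The coordinates of $\xi$ can have opposite signs exactly when both vertices are marked. This gives the following table.
\[\renewcommand{\arraystretch}{1.5}
\begin{array}{|c|c|c|c|c|}\hline
|J|&\text{triangle}&\text{area}&\text{choices of }\xi&2\Delta/(p-1)\\\hline
2&P_0P_1P_2&\frac1{2p(p+1)}&4&y\\\hline
1&P_1P_2P_3&\frac{p-1}{p(p+1)(p^2+1)}&2&x+y\\\hline
\end{array}\]
The two cases therefore have probabilities in the ratio $(p^2+1):(p-1)$. A linear function of a uniform point of a triangle has a triangular law, whose three parameters are its values at the vertices. This proves the corollary. \qed

As a check, $\xi/(p-1)$ ranges over a parallelogram of area $4/(p^2-1)$. So the table gives probability $(p^2-1)/(p^2+1)$ to $J\ne\emptyset$. This agrees with the proportion $(q-1)/(q+1)$ of $\gp$-new forms given by the usual dimension formulas.

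\end{document}
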